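\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\del}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}

\begin{document}
\title{A Non-Archimedean Donaldson-Uhlenbeck-Yau Theorem and Mirror Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove a Donaldson-Uhlenbeck-Yau theorem over non-Archimedean fields, and use it to determine the adiabatic limit of Hermitian-Yang-Mills (HYM) connections. Our varieties are the totally degenerate abelian varieties, which are the algebraic form of tori at a large complex structure limit. The dimension, the rank and the ground field are arbitrary. In particular, $p$-adic fields and fields of positive characteristic are allowed.

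The problem has two sources, which we recall first.\\

\noindent
\textbf{Adiabatic limit.}
Mirror symmetry predicts that stable bundles correspond to special Lagrangians. Fukaya \cite[conjecture 5.5]{F} proposed to find the Lagrangian by shrinking the fibers of a Lagrangian torus fibration and recording the limiting holonomy of the HYM connection along them. Nishinou \cite{N} carried this out in rank two on complex $2$-tori, and Datar, Jacob and Zhang \cite{DJZ} treated K3 surfaces under assumptions on the spectral covers. These limits are taken along subsequences, and the Lagrangian may depend on the subsequence \cite[remark 2.8]{N}. In \cite{DJ, FZ} the limit is known beforehand, but there the bundle and the complex structure are fixed and the fibers are holomorphic.

For a family of bundles on a degenerating family of varieties, one wants a single Lagrangian which is determined by the algebraic family and to which the whole family of connections converges.\\

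\noindent
\textbf{Non-Archimedean K\"ahler geometry.}
A degenerating family is a variety over $\C((t))$, and Kontsevich and Tschinkel \cite{KT} proposed to develop K\"ahler geometry over such fields. The analogue of Yau's theorem was proved by Liu \cite{Liu} for totally degenerate abelian varieties, and by Boucksom, Favre and Jonsson \cite{BFJ} in much greater generality. It is now a basic tool for the metric SYZ conjecture \cite{Li}.

A corresponding analogue of the theorem of Donaldson, Uhlenbeck and Yau \cite{D, UY} belongs to the program of Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP}, who construct harmonic norms on quiver representations; see also \cite{BB}. Other close relatives are Langton's semistable reduction \cite{La}, harmonic norms on local systems \cite{GS}, and the tropicalization of semi-homogeneous bundles \cite{GKUW}. We know of no earlier existence theorem for general stable bundles on totally degenerate abelian varieties of dimension at least two.\\

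We show that a torsion free sheaf $E$ on such a variety is slope semistable if and only if it carries an HYM norm (theorem \ref{A}). The gradients of the norm form a Lagrangian multisection $\Xi_E$ of the mirror, which is special in the adiabatic sense and does not depend on the norm (theorem \ref{B}). For a meromorphic family of stable bundles, the fiberwise holonomies of the HYM connections converge to $\Xi_E$, without passing to a subsequence (theorem \ref{C}).

The main ideas are as follows. A non-Archimedean norm has no curvature tensor, so we impose only an inequality: up to a fixed quadratic term, the logarithm of the norm of every section is subharmonic. The key step is to show that this inequality forces equality. We count the points where sections of $E\otimes L^k$ attain their maxima. The Riemann-Roch formula bounds their number from below, subharmonicity bounds it from above, and the two bounds agree in their two leading terms. Since the maximum of two ultrametric norms is again one, uniqueness follows at once, and existence can be proved by Perron's method.

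The count combines the Alexandrov-Bakelman-Pucci argument with the comparison of local upper bounds and Riemann-Roch used for Bergman kernels \cite{Be}. Perron's method for families of complex norms goes back to Coifman and Semmes \cite{CS}, and our zeroth order perturbation is modelled on that of \cite{UY}.

The main results are stated in section 2, and section 3 contains preliminary reductions. The counting inequality is proved in section 4. Section 5 derives uniqueness and the Lagrangian from it, and section 6 derives existence. In section 7 we pass to complex degenerations and finish the proofs. Section 8 discusses the scope of the results.\\

\noindent
\textbf{Conventions.}
Constants $C,c>0$ may change from line to line. They do not depend on the large integer $k$ unless written $C_k$. We write $|Z|$ for the Lebesgue measure of $Z$. Stability always means slope stability.

\section{Review of degenerate abelian varieties}

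Let $K$ be a field, complete for a nontrivial non-Archimedean absolute value. Let $T$ be a split torus of dimension $n$ with character lattice $M$, and put $V=\operatorname{Hom}(M,\R)$. A point of $T^{an}$ lies over $x\in V$ if $|z^m|=e^{m\cdot x}$ there for all $m\in M$. For an entire function $f=\sum a_mz^m$ on $T^{an}$ put
$$
|f|_x=\max_m|a_m|e^{m\cdot x}.
$$
If $f\neq0$, then $\log|f|_x$ is convex and piecewise affine, with gradients in $M$. Let $H_x$ be the completion of the function field of $T$ for $|\cdot|_x$.

We consider an abelian variety $A$ with $A^{an}=T^{an}/\Lam$, where $\Lam\subset T(K)$ maps isomorphically onto a lattice of $V$, also written $\Lam$. See \cite{BL} for the following facts. Each line bundle $D$ on $A$ has a trivialization over $T^{an}$ and a polynomial $q_D$ on $V$ of degree at most two, such that $|f|_xe^{-q_D(x)}$ is a $\Lam$-invariant norm. We call it the canonical norm.

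Fix an ample line bundle $L$ and put $q=q_L$. The Hessian of $q$ is positive definite, and we take it as the inner product of $V$. Then $M$ becomes a lattice in $V$, containing $\Lam$ with index $d=L^n/n!$.

\begin{defn}
The base is $B=V/\Lam$. The mirror of $A$ is $B\times V/M$, with coordinates $(x,\xi)$ and symplectic form $\sum dx_j\wedge d\xi_j$.
\end{defn}

Let $E$ be a torsion free coherent sheaf of rank $r>0$ on $A$. Put
$$
\mu=\mu(E)=\frac{c_1(E)\cdot L^{n-1}}{rL^n},\qquad
\operatorname{disc}(E)=n(n-1)\Big(r\mu^2-\frac{2\,ch_2(E)\cdot L^{n-2}}{L^n}\Big),
$$
with $\operatorname{disc}(E)=0$ if $n=1$. For a line bundle we have $\Delta q_D=n\mu(D)$.

Write $\Gamma(E)$ for the space of sections of the pullback of $E$ to $T^{an}$. The point $|\cdot|_x$ lies over the generic point of $A$, so the fiber $E_x$ there is an $r$-dimensional $H_x$-vector space. An embedding $E\to(L^{k_0})^{\oplus r}$ and the maximum of the canonical norms give norms $N^0_x$ on the $E_x$. Different embeddings give uniformly equivalent norms.

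A \emph{seminorm} on $E$ is a $\Lam$-invariant family $N=(N_x)_{x\in V}$ of ultrametric seminorms on the $E_x$ with $N\le CN^0$. It is a \emph{norm} if also $N\ge cN^0$. For $\s\in\Gamma(E)$ we write
$$
v_\s(x)=\log N_x(\s),\qquad v^0_\s(x)=\log N^0_x(\s).
$$

\begin{defn}
A seminorm is a \emph{$\lam$-subsolution} if, for every $\s\in\Gamma(E)$, the function $v_\s+\frac\lam2|x|^2$ is subharmonic or identically $-\infty$. An \emph{HYM norm} is a norm which is a $\mu(E)$-subsolution.
\end{defn}

For a smooth hermitian metric on a compact K\"ahler manifold, the corresponding condition on local holomorphic sections says that the mean curvature is at most the Einstein constant. By the Chern-Weil formula this is equivalent to the HYM equation.

We use two notions from \cite{BE}. The determinant of $N_x$ is given by $\det N_x(\omega)=\inf\prod N_x(e_a)$, over all $e_1\wedge\dots\wedge e_r=\omega$. The relative spectrum of two norms which are diagonal in a common basis is the list of the numbers $\log(N'_x(e_a)/N_x(e_a))$. It extends to all pairs of norms by continuity, and its sum is $\log(\det N'_x/\det N_x)$.

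Our main result is the following.

\begin{thm}\label{A}
A torsion free sheaf $E$ on $A$ is semistable with respect to $L$ if and only if it carries an HYM norm.

The determinant of an HYM norm is almost everywhere a constant multiple of the canonical norm of $\det E$. The relative spectrum of two HYM norms is almost everywhere constant. If $n\le3$, the functions $v_\s$, $\s\ne0$, of an HYM norm are continuous.
\end{thm}

A multisection of the mirror is a map $B\to\Sym^r(V/M)$. We give $\Sym^r(V/M)$ the matching distance, and define Sobolev maps through a bi-Lipschitz embedding in a Euclidean space.

\begin{thm}\label{B}
A semistable sheaf $E$ determines a multisection $\Xi_E=\{\xi_1,\dots,\xi_r\}$ of class $W^{1,2}$, which is unchanged by extension of $K$. For every HYM norm and every $\s\neq0$, the gradient $\nabla v_\s(x)$ is a point of $\Xi_E(x)$ for almost every $x$. The approximate differentials $S_a$ of the sheets satisfy
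\begin{equation}\label{slag}
S_a^{T}=S_a,\qquad \tr S_a=-n\mu,\qquad
\frac1{|B|}\int_B\sum_a|S_a+\mu I|^2\le\operatorname{disc}(E).
\end{equation}
If $n=2$ and $\mu=0$, the graph of $\Xi_E$ is a special Lagrangian cycle, namely a complex curve after hyperK\"ahler rotation.
\end{thm}

The first equation in (\ref{slag}) is the Lagrangian condition. The second is the limit as $\ep\to0$ of the special Lagrangian condition that $\det(I+i\ep S_a)$ has constant argument. The multiplicities of $\Xi_E$ are defined in section 4.

Now let $K_0$ be the field of meromorphic germs at $t=0$, and let $K=\C((t))$ with $|t|=e^{-1}$. Suppose that $\Lam$, $L$ and a vector bundle $E$ are defined over $K_0$. For small $t\neq0$ we get $A_t=T(\C)/\Lam_t$, $L_t$ and $E_t$. Every maximal degeneration of polarized abelian varieties has this form after a finite base change.

Put $\ep=1/\log|t|^{-1}$, with the complex absolute value, and write $z=\exp(x/\ep+i\theta)$. For the flat K\"ahler metric in $c_1(L_t)$, the tori $T_{t,x}$ on which $x$ is constant are the collapsing special Lagrangian fibers.

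\begin{thm}\label{C}
Suppose that $E_t$ is stable for all small $t\ne0$, and let $\nabla^t$ be its HYM connection. As $t\to0$, the restrictions $\nabla^t|_{T_{t,x}}$ converge in measure to the flat connections
$$
\bigoplus_{a=1}^r\big(d+i\,\xi_a(x)\cdot d\theta\big),\qquad \Xi_E(x)=\{\xi_1(x),\dots,\xi_r(x)\}.
$$
That is, fix $\eta>0$, an integer $l$ and a ball in $V$. Outside a subset of the ball whose measure tends to zero, the two connections are $\eta$-close in $C^l$, in the coordinates $\theta$ and a suitable unitary gauge.
\end{thm}

These theorems also apply in the opposite direction, to a sheaf glued from a given Lagrangian.

\begin{cor}\label{D}
Let $N$ be a norm on $E$ whose functions $v_\s$, $\s\neq 0$, are continuous. Let $Z\subset B$ be closed, of finite $(n-2)$-dimensional Hausdorff measure. Suppose that over a neighbourhood of each point of $B\setminus Z$ there are an analytic frame $e_a$ and functions $f_a$ with
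$$
N_x\Big(\sum g_ae_a\Big)=\max_a|g_a|_xe^{f_a(x)},\qquad\Delta f_a=-n\mu .
$$
Then $E$ is semistable and $\Xi_E=\{\nabla f_1,\dots,\nabla f_r\}$. If the graph of this multisection is a connected $r$-sheeted covering of $B\setminus Z$, then $E$ is geometrically stable. If moreover $E$ is a meromorphic family of bundles, its HYM connections converge to the given multisection.
\end{cor}

\section{Set up and outline}

Call $v$ quasi-subharmonic if $v+C|x|^2$ is subharmonic for some $C$. We use the following facts; see \cite[chapter 3]{Ho}.
\begin{itemize}
\item[(S1)] The value $v(x)$ is the limit of the means of $v$ on small balls about $x$. So an inequality between two such functions holds everywhere if it holds almost everywhere.
\item[(S2)] For fixed $C$, a sequence which is locally bounded above has a subsequence which tends to $-\infty$ locally uniformly or converges in $W^{1,1}_{loc}$. A continuous upper bound for the limit holds for the subsequence up to $o(1)$ on compact sets (Hartogs' lemma).
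\item[(S3)] At almost every $x$, the gradient $\nabla v$ is approximately differentiable \cite{ABC}, and $v(x+h)\le v(x)+\nabla v(x)\cdot h+o(|h|)$.
\end{itemize}
The last inequality follows from the $L^1$ differentiability of Sobolev functions and the mean value inequality.

Suppose we are given a $\Lam$-equivariant family of functions $v_\s$, $\s\in\Gamma(E)$, each quasi-subharmonic or $-\infty$, such that almost everywhere
\begin{equation}\label{ax}
v_{f\s}=\log|f|+v_\s,\qquad v_{\s+\tau}\le\max(v_\s,v_\tau),\qquad v_\s\le v^0_\s+C.
\end{equation}
By (S1) these relations hold everywhere, so the $v_\s$ come from a unique seminorm. In particular, by (S2), a family of $\lam$-subsolutions bounded by $CN^0$ has a limit along any ultrafilter.

Choose $k_1$ and sections $s_i$ which generate $E\otimes L^{k_1}$, such that $s_1,\dots,s_r$ form a generic frame. For every seminorm,
\begin{equation}\label{sup}
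\sup\log(N/N^0)=\max_i\sup_x\,(v_{s_i}-k_1q)+O(1).
\end{equation}
By Kiehl's theorem the $s_i$ generate $\Gamma(E)$, and also the sections over the affinoid above any polytope. So their combinations with Laurent polynomial coefficients are dense over each such affinoid.

Let $N$ be a subsolution. The rational sections on which $N$ vanishes identically form the generic fiber of a saturated subsheaf $F$. We call $N$ \emph{nondegenerate} if $F=0$. If $N\neq0$, then $N$ descends to a nondegenerate subsolution on $E/F\ne0$, since $\Gamma(E)\to\Gamma(E/F)$ is onto.

\begin{lem}\label{base}
Let $K'$ be a complete extension of $K$. An HYM norm on $E_{K'}$ restricts to one on $E$, and an HYM norm on $E$ extends by scalars to one on $E_{K'}$.
\end{lem}
\begin{proof}
The first assertion is clear. The map $H_x\otimes_KK'\to H'_x$ is isometric, as one checks on polynomials. So the extended norm is the tensor product norm on $E_x\otimes_KK'$. Given $\eta>0$, write $\s\in\Gamma(E)\otimes_KK'$ as $\sum c_j\s_j$, with the $c_j$ orthogonal over $K$ up to a factor $e^\eta$. Then $v_\s$ is within $\eta$ of $\max_j(\log|c_j|+v_{\s_j})$. Hence $v_\s+\frac\mu2|x|^2$ is subharmonic. General sections follow by density.
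\end{proof}

\begin{convention}
In sections 4 to 6 we assume that $K$ is \emph{large}: algebraically closed and spherically complete, with $|K^\times|=\R_{>0}$. Then every finite dimensional normed $K$-space has an orthonormal basis. Its \emph{reduction} is the closed unit ball modulo the open one. Vectors of the unit ball are orthonormal exactly when their reductions are independent.
\end{convention}

For $\alpha\in V$ there is a line bundle $L_{k,\alpha}$, algebraically equivalent to $L^k$, with polynomial
$$
q_{k,\alpha}(x)=\tfrac k2|x|^2-\alpha\cdot x .
$$
We choose it to depend only on $\alpha$ modulo $M$; a change of $\alpha$ by an element of $M$ changes the trivialization by a monomial. A section of $E\otimes L_{k,\alpha}$ on $A$ gives an element $\s\in\Gamma(E)$ for which $v_\s-q_{k,\alpha}$ is periodic.

\begin{lem}\label{unif}
Let $N$ be a nondegenerate subsolution. For all $\alpha$ and all sections $\s$ of $E\otimes L_{k,\alpha}$,
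$$
\sup(v^0_\s-q_{k,\alpha})\le\sup(v_\s-q_{k,\alpha})+C_k .
$$
\end{lem}
\begin{proof}
Take a nonzero section $\vartheta$ of $L^{k+1}\otimes L_{k,\alpha}^{-1}$. The logarithm of its canonical norm is periodic with Hessian at least $-I$, so its oscillation is bounded independently of $\alpha$. The product $\vartheta\s$ lies in the fixed finite dimensional space $H^0(E\otimes L^{k+1})$, where the supremum norms of $N$ and $N^0$ are equivalent.
\end{proof}

The plan is now as follows. We show that a nondegenerate $\lam$-subsolution exists only if $\lam\ge\mu$ (corollary \ref{slope}), and that it is an HYM norm if $\lam=\mu$ (proposition \ref{det}). We then construct subsolutions on $E$ and on its dual at the same time. For stable $E$, the two slope inequalities force $\lam=\mu$.

\section{The peaks of sections}

In this section $N$ is a nondegenerate $\lam$-subsolution. Let $\widetilde E_x$ be the reduction of $(E_x,N_x)$. For $\xi\in V$, let $\widetilde E_{x,\xi}\subset\widetilde E_x$ consist of the classes of those $\s\in\Gamma(E)$ with $v_\s(x)\le 0$ and
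$$
v_\s(x+h)\le\xi\cdot h+o(|h|).
$$
This is a vector space over the residue field of $K$. We call its dimension $\nu(x,\xi)$ the \emph{multiplicity} of the slope $\xi$ at $x$. Multiplication by a monomial $cz^m$ with $|cz^m|_x=1$ identifies $\widetilde E_{x,\xi}$ with $\widetilde E_{x,\xi+m}$. So $\nu$ is a function on the mirror.

\begin{lem}\label{orth}
Let $\xi$ run over representatives of $V/M$, and choose a basis of each $\widetilde E_{x,\xi}$. Sections representing these vectors are orthonormal over $H_x$. In particular $\sum_{\xi\in V/M}\nu(x,\xi)\le r$.
\end{lem}
\begin{proof}
We claim that the sum of all the $\widetilde E_{x,\xi}$, $\xi\in V$, is direct. Otherwise there are sections $\s_1,\dots,\s_l$ of norm one at $x$, with distinct slopes $\xi_i$, whose sum has norm less than one at $x$. By upper semicontinuity the norm of the sum is at most $e^{-c}$ near $x$. Take $\xi_1$ to be an extreme point of the convex hull of the $\xi_i$. Then
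$$
v_{\s_1}(x+h)\le\min\Big(\xi_1\cdot h,\ \max_{i\ge2}\xi_i\cdot h\Big)+o(|h|).
$$
The mean of the right side over $|h|\le\rho$ is at most $-c\rho$ for small $\rho$. The mean of the left side is at least $-C\rho^2$. This contradiction proves the claim.

So the chosen vectors are independent over the ring generated by the reduced monomials. Its fraction field is the residue field of $H_x$.
\end{proof}

Fix a large $k$, so that $h^0(E\otimes L_{k,\alpha})=\chi(E\otimes L^k)$ for all $\alpha$. On $H^0(E\otimes L_{k,\alpha})$ put
$$
\|\s\|_x=e^{v_\s(x)-q_{k,\alpha}(x)},\qquad \|\s\|=\max_x\|\s\|_x .
$$
For $\xi=kx-\alpha$, let $p_k(x,\xi)$ be the codimension of the subspace $\{\|\s\|_x<1\}$ in the reduction for $\|\cdot\|$. These subspaces have zero intersection, since the maximum is attained. Hence
\begin{equation}\label{low}
\sum_{x\in B}p_k(x,kx-\alpha)\ge\chi(E\otimes L^k).
\end{equation}
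After scaling, there are $p_k(x,\xi)$ sections which are orthonormal over $K$ for $N_x$ and satisfy
\begin{equation}\label{peak}
v_\s(x+h)\le\xi\cdot h+\tfrac k2|h|^2 .
\end{equation}
To have a measurable function, we replace $p_k$ by its upper semicontinuous envelope $\nu_k$ on the mirror.

\begin{lem}\label{usc}
For every $R>0$ there are $\nu_k(x,\xi)$ sections which are orthonormal over $K$ for $N_x$ and satisfy (\ref{peak}) for $|h|\le R$. In particular $\nu_k\le\nu$.
\end{lem}
\begin{proof}
Put $l=\nu_k(x,\xi)$. Take $(x_j,\xi_j)\to(x,\xi)$ with $p_k(x_j,\xi_j)=l$, and corresponding sections $\s_{j,1},\dots,\s_{j,l}$. By lemma \ref{unif} they are uniformly bounded for $N^0$ over a polytope containing $B_{R+1}(x)$. Submodules of finite affinoid modules are closed, so these sections are combinations of the $s_i$ with uniformly bounded analytic coefficients.

Truncate these Laurent series at a fixed high degree. The errors are uniformly as small as we like on the closed ball $B_R(x)$. They affect neither the orthonormality at $x_j$ nor the upper bounds on that ball. Thus we may assume that all $\s_{j,a}$ lie in one finite dimensional space $W\subset\Gamma(E)$.

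Give $W$ the seminorm $\max_{|h|\le R}\exp(v_\s(x+h)-\xi\cdot h-\frac k2|h|^2)$ and divide by its kernel. Choose an orthonormal basis such that $e_1,\dots,e_{l'}$ are orthonormal for $N_x$ and the other vectors have $N_x<1$. The latter have norm at most $e^{-c}$ near $x$. The coefficients of $\s_{j,a}$ have absolute value at most $1+o(1)$.

If $l'<l$, some combination of the $\s_{j,a}$ with largest coefficient one has no component along $e_1,\dots,e_{l'}$. For large $j$ its norm at $x_j$ is less than one, contradicting orthonormality. So $l'\ge l$.
\end{proof}

\begin{prop}\label{count}
For almost every $x$, each $\xi$ with $\nu_k(x,\xi)>0$ has a symmetric matrix $S=S(x,\xi)$, independent of $k$, with $S\le kI$ and $\tr S\ge-n\lam$. Every section with $v_\s(x)=0$ which satisfies (\ref{peak}) for small $h$ satisfies
\begin{equation}\label{second}
v_\s(x+h)\le\xi\cdot h+\tfrac12Sh\cdot h+o(|h|^2).
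\end{equation}
Moreover,
\begin{equation}\label{main}
\frac{\chi(E\otimes L^k)}d\le\frac1{|B|}\int_B\sum_\xi\nu_k(x,\xi)\det\big(kI-S(x,\xi)\big)\,dx .
\end{equation}
\end{prop}
\begin{proof}
Among the functions $v_\s\not\equiv-\infty$ choose a countable family which is dense in $L^1_{loc}$. Let $\zeta_j:V\to V/M$ be their gradients. By (S3) and lemma \ref{orth}, the set $\{\zeta_j(y)\}_j$ has at most $r$ elements for almost every $y$. By (S2), for any $\s$ with $v_\s\not\equiv-\infty$, it contains $\nabla v_\s(y)$ for almost every $y$.

The $\zeta_j$ are approximately differentiable almost everywhere. So, up to a null set, $V$ is a countable disjoint union of measurable pieces with the following property. On each piece, $\{\zeta_j(y)\}_j$ is listed without repetition by finitely many fixed $\zeta_j$, and these are Lipschitz on the piece. Let $x$ be a density point of a piece at which they are differentiable along the piece.

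Let $\s$ be as in the statement. The functions
$$
u_\rho(h)=\rho^{-2}\big(v_\s(x+\rho h)-\rho\,\xi\cdot h\big)
$$
satisfy $u_\rho(0)=0$, $u_\rho\le\frac k2|h|^2$ and $\Delta u_\rho\ge-n\lam$. By (S2) they are precompact in $W^{1,1}_{loc}$. Thus $\xi$ is the approximate limit of $\nabla v_\s$ at $x$. So $\xi=\zeta_j(x)$ for one of the listed indices, and $\nabla v_\s=\zeta_j$ on a set of density one at $x$.

Let $S$ be the differential of $\zeta_j$ at $x$. Every limit of the $u_\rho$ as $\rho\to0$ has gradient $Sh$, and it vanishes at $0$ by Hartogs' lemma and the upper bound. Hence $S$ is symmetric and the limit is $\frac12Sh\cdot h$. This gives the two inequalities for $S$, and Hartogs' lemma gives (\ref{second}).

Next we show that the exceptional points $x$ affect (\ref{low}) only for a null set of $\alpha$. Let $(x_i,\xi_i)$, $0\le i\le r$, lie in the support of $\nu_k$, with all $x_i$ in one ball of radius $\rho\le1$. Take sections $\s_i$ from lemma \ref{usc}. By the same compactness, the mean of $|\nabla v_{\s_i}-\xi_i|$ over the ball is at most $C_k\rho$. At almost every point two of the $r+1$ gradients agree modulo $M$. So two of the $\xi_i$ are within $C_k\rho$ in $V/M$.

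It follows that the slopes over the ball lie in $r$ balls of radius $C_k\rho$. The corresponding values of $\alpha=kx-\xi$ have measure at most $C_k\rho^n$. Therefore null sets of $x$ give null sets of $\alpha$.

Finally, integrate (\ref{low}) over $\alpha\in V/M$, whose volume is $|B|/d$. The area formula for the Lipschitz maps $x\mapsto kx-\zeta_j(x)$ gives (\ref{main}).
\end{proof}

The Riemann-Roch formula reads
\begin{equation}\label{RR}
\frac{\chi(E\otimes L^k)}d=r(k+\mu)^n-\tfrac12\operatorname{disc}(E)k^{n-2}+O(k^{n-3}).
\end{equation}

\begin{cor}\label{slope}
If $E$ has a nondegenerate $\lam$-subsolution, then $\mu(E)\le\lam$.
\end{cor}
\begin{proof}
Since $kI-S\ge0$, we have $\det(kI-S)\le(k-\frac1n\tr S)^n\le(k+\lam)^n$. So the right side of (\ref{main}) is at most $r(k+\lam)^n$. Compare with (\ref{RR}) as $k\to\infty$.
\end{proof}

\section{Uniqueness and the Lagrangian multisection}

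Let $N$ be a nondegenerate $\mu$-subsolution. Let $G_k\subset B$ be the set where $\sum_\xi\nu_k(x,\xi)=r$. Put $b=\frac1n\tr S+\mu$, so that $0\le b\le k+\mu$. Then
$$
\det(kI-S)\le(k+\mu-b)^n\le(k+\mu)^n-(k+\mu)^{n-1}b .
$$
Inserting this in (\ref{main}) and using (\ref{RR}), we obtain
\begin{equation}\label{good}
|B\setminus G_k|\le\frac C{k^2},\qquad
\int_{G_k}\sum_\xi\nu_k\,(\tr S+n\mu)\le\frac Ck .
\end{equation}
At $x\in G_k$ we have $\nu_k=\nu$. Lemmas \ref{orth} and \ref{usc} give sections $\s_1,\dots,\s_r$, with slopes $\xi_a$, which satisfy (\ref{peak}) for $|h|\le R$ and form an orthonormal basis of $E_x$. We call them a \emph{peak frame} at $x$.

Put $D=\det E$, and let $w:B\to[-\infty,\infty)$ be the logarithm of the ratio of $\det N$ to the canonical norm. For sections with $\s_1\wedge\dots\wedge\s_r=f\neq0$ we have
\begin{equation}\label{had}
w(y)\le\sum_av_{\s_a}(y)-\log|f|_y+q_D(y).
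\end{equation}
Equality holds where the sections are orthonormal. The function $w$ is the infimum of these right sides, so it is upper semicontinuous.

\begin{prop}\label{det}
The function $w$ equals a finite constant almost everywhere, and is nowhere smaller than this constant. Consequently $N$ is an HYM norm.
\end{prop}
\begin{proof}
Apply (\ref{had}) to a peak frame at $x\in G_k$. Since $\log|f|$ is convex, there is a vector $\ell$ with
$$
w(x+h)\le w(x)+\ell\cdot h+Ck|h|^2\qquad(|h|\le R).
$$
Taking for $h$ the vectors of a basis of $\Lam$ and their negatives, we bound $\ell$ independently of large $R$. So we may let $R\to\infty$.

Let $w_k$ be the infimum of all functions of the form $Ck|y|^2+\text{affine}$ which lie above $w$. It is finite and periodic, its Hessian is at most $2CkI$, and it equals $w$ on $G_k$. At almost every density point of $G_k$, Alexandrov's theorem, (\ref{second}) and (\ref{had}) bound the pointwise Laplacian of $w_k$ by
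$$
\sum_\xi\nu_k\tr S+\Delta q_D=\sum_\xi\nu_k(\tr S+n\mu).
$$
Off $G_k$ it is at most $Ck$, and the singular part of $\Delta w_k$ is nonpositive. By (\ref{good}), the positive part of the measure $\Delta w_k$ has mass at most $C/k$. Since $\int_B\Delta w_k=0$, so does the negative part. Hence $w_k$ is within $C/k$ of a constant in $L^1(B)$.

As $|B\setminus G_k|\to0$, the function $w$ is almost everywhere a finite constant. The lower bound follows by upper semicontinuity. Finally, $N\le CN^0$ and $\det N\ge c\det N^0$ imply $N\ge cN^0$.
\end{proof}

\begin{cor}\label{uniq}
The relative spectrum $(\lam_a)$ of two HYM norms $N,N'$ is almost everywhere constant.
\end{cor}
\begin{proof}
For each rational $s$, the norm $\max(N',e^sN)$ is HYM. By the proposition, $\sum_a\max(\lam_a(x),s)$ is almost everywhere constant. These sums determine the spectrum.
\end{proof}

From now on we remove from $G_k$ the null set where $w$ exceeds its constant value.

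\begin{lem}\label{normal}
Let $\s_a$ be a peak frame at $x\in G_k$, with $R\ge1$. For $y=x+h$ with $|h|\le1$, and $g_a\in H_y$ not all zero,
\begin{equation}\label{two}
\Big|\log N_y\Big(\sum g_a\s_a\Big)-\max_a\big(\log|g_a|_y+\xi_a\cdot h\big)\Big|\le Ck|h|^2 .
\end{equation}
If $f=\s_1\wedge\dots\wedge\s_r$, then $\log|f|$ is affine on $B_{c/k}(x)$.
\end{lem}
\begin{proof}
Since $w(y)\ge w(x)$, the inequalities (\ref{had}) and (\ref{peak}) give
$$
\log|f|_y\le\log|f|_x+\Big(\sum\xi_a+\nabla q_D(x)\Big)\cdot h+Ck|h|^2 .
$$
So the convex function $\log|f|$ is differentiable at $x$, with the gradient shown. Its gradients at nearby $y$ differ from this by at most $Ck|h|$. They lie in $M$, which proves the last assertion.

Convexity and $w(y)\ge w(x)$ now give
$$
\log\det N_y(\s_1\wedge\dots\wedge\s_r)\ge\sum\xi_a\cdot h-C|h|^2 .
$$
The upper bound in (\ref{two}) is (\ref{peak}). The lower bound follows from
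$$
|g_a|_y\det N_y(\s_1\wedge\dots\wedge\s_r)\le N_y\Big(\sum g_b\s_b\Big)\prod_{b\ne a}N_y(\s_b).
$$
\end{proof}

For $x\in\bigcup_kG_k$, let $\Xi_N(x)$ be the $r$-tuple of slopes at $x$, counted with the multiplicities $\nu$.

\begin{lem}\label{lip}
Let $N,N'$ be HYM norms. Let $x\in G_j$ for $N$ and $x'\in G_{j'}$ for $N'$, with $j,j'\le k$. Then
$$
\operatorname{dist}\big(\Xi_N(x),\Xi_{N'}(x')\big)\le Ck|x-x'| .
$$
\end{lem}
\begin{proof}
Since $V/M$ is compact, we may assume that $k|x-x'|$ is small. Take any $\rho>0$ with $|x-x'|\le\rho\le c/k$. Write the two peak frames as $\s'_a=\sum_bg_{ab}\s_b$. For index sets $I,J$ of size $l$, let $g_{IJ}$ be the corresponding minor, and put
$$
\psi_{IJ}(y)=\log|g_{IJ}|_y+\sum_{b\in J}\xi_b\cdot(y-x)-\sum_{a\in I}\xi'_a\cdot(y-x').
$$
By Cramer's rule $f^lg_{IJ}$ is entire. So, by lemma \ref{normal}, $\log|g_{IJ}|$ is convex on $B_\rho(x)$ with gradients in $M$, unless $g_{IJ}=0$.

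Let $c_l$ be the sum of the $l$ largest numbers in the relative spectrum of $N$ with respect to $N'$. By (\ref{two}) and corollary \ref{uniq},
$$
\Big|\max_{I,J}\psi_{IJ}-c_l\Big|\le Ck\rho^2
$$
almost everywhere on $B_\rho(x)$, and so everywhere by continuity. If $(I,J)$ attains the maximum at $x$, convexity bounds all subgradients of $\psi_{IJ}$ at $x$ by $Ck\rho$. Hence $\sum_J\xi_b-\sum_I\xi'_a$ is within $Ck\rho$ of $M$.

Gaussian elimination over $H_x$, with the largest weighted entry as pivot at each step, gives maximizing pairs with $I_1\subset\dots\subset I_r$ and $J_1\subset\dots\subset J_r$. Taking successive differences matches the $\xi_b$ with the $\xi'_a$, up to $Ck\rho$ in $V/M$.
\end{proof}

Thus $\Xi_N=\Xi_{N'}$ almost everywhere. We denote this multisection by $\Xi_E$.

\begin{prop}\label{lag}
The multisection $\Xi_E$ is of class $W^{1,2}$ and satisfies (\ref{slag}).
\end{prop}
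\begin{proof}
Let $g(x)$ be the least $k$ with $x\in G_k$. It is integrable by (\ref{good}). Lemma \ref{lip} gives
$$
\operatorname{dist}(\Xi_E(x),\Xi_E(x'))\le C\big(g(x)+g(x')\big)|x-x'| .
$$
So $\Xi_E\in W^{1,1}$ by \cite{Ha}. Its sheets are the maps $\zeta_j$ in the proof of proposition \ref{count}, so their differentials are the symmetric matrices $S$.

Since $\sum k^{-2}<\infty$, almost every $x$ lies in $G_k$ for all large $k$. The second inequality in (\ref{good}), whose integrand is nonnegative, gives $\tr S_a=-n\mu$. Therefore
$$
0\le k^{2-n}\big((k+\mu)^n-\det(kI-S_a)\big)\longrightarrow\tfrac12|S_a+\mu I|^2 .
$$
Now (\ref{main}), (\ref{RR}) and Fatou's lemma give the integral bound in (\ref{slag}).
\end{proof}

\section{Existence of Hermitian-Yang-Mills norms}

For $0<\delta<1$ we consider norms whose functions $v_\s$, $\s\ne0$, are quasi-subharmonic and satisfy
\begin{equation}\label{pert}
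\Delta v_\s\ge\delta(v_\s-v^0_\s)-n\mu,\qquad |v_\s-v^0_\s|\le C/\delta .
\end{equation}
Here $C$ does not depend on $\delta$. On the dual sheaf $E^*$, condition (\ref{pert}) is understood with the slope $-\mu$ and with the dual $N^{0*}$ of $N^0$. The functions $v^{0*}_\ell$ of $N^{0*}$ are continuous.

\begin{lem}\label{perron}
There are norms $N$ on $E$ and $N^\dagger$ on $E^*$ which satisfy (\ref{pert}), such that $N^\dagger$ is at least the dual norm $N^*$.
\end{lem}
\begin{proof}
Since $\Delta v^0_\s\ge-nk_0$, the norm $e^{-C/\delta}N^0$ satisfies the differential inequality for large $C$. For any norm satisfying it, the periodic functions $u=v_{s_i}-k_1q$ obey $\Delta u\ge\delta u-C$. So $u\le C/\delta$, and (\ref{sup}) gives $N\le e^{C/\delta}N^0$.

Thus the norms $N\ge e^{-C/\delta}N^0$ which satisfy the differential inequality form a nonempty bounded class. It is closed under maxima. For each $\s$, take the upper semicontinuous regularization of the supremum of $v_\s$ over the class. For finitely many $\s$ at a time, these functions are almost everywhere the limits along one increasing sequence of norms. So they satisfy (\ref{ax}) and (\ref{pert}), and define the largest element $N$ of the class.

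Let $0\ne\ell\in\Gamma(E^*)$, and let $v^\dagger_\ell$ be the upper semicontinuous regularization of $\log N^*_x(\ell)$. Let $U$ be a small ball. Let $u$ be continuous on $\overline U$, with
$$
\Delta u=\delta(u-v^{0*}_\ell)+n\mu\ \text{ in }U,\qquad u>v^\dagger_\ell\ \text{ on }\del U .
$$
Over $U$ consider the seminorm $N'_x(\s)=e^{-u(x)}|\ell(\s)|_x$. If $\ell(\s)\neq0$, then $\log|\ell(\s)|$ is convex and at most $v^{0*}_\ell+v^0_\s$. Hence
$$
\Delta v'_\s\ge-\Delta u=\delta(-u+v^{0*}_\ell)-n\mu\ge\delta(v'_\s-v^0_\s)-n\mu .
$$
Also $N'\le N$ near $\del U$. So replacing $N$ by $\max(N,N')$ over $U$, and likewise over its $\Lam$-translates, gives a member of the class. By maximality $N'\le N$. Hence $v^\dagger_\ell\le u$ in $U$.

This comparison property means that $v^\dagger_\ell$ is a subsolution of the linear equation satisfied by $u$, which is the inequality required on $E^*$. The $v^\dagger_\ell$ satisfy (\ref{ax}), and they satisfy the bounds in (\ref{pert}) because $v^{0*}_\ell$ is continuous. So they define $N^\dagger$.
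\end{proof}

\begin{prop}\label{stable}
A stable sheaf carries an HYM norm.
\end{prop}
\begin{proof}
Let $N_\delta$, $N^\dagger_\delta$ be as in the lemma, and put
$$
c_\delta=\sup\log(N_\delta/N^0),\qquad c^\dagger_\delta=\sup\log(N^\dagger_\delta/N^{0*}).
$$
Since $N^\dagger_\delta\ge N_\delta^*$, we have $c_\delta+c^\dagger_\delta\ge0$. Let $a$ and $a^\dagger$ be the limits of the bounded quantities $\delta c_\delta$ and $\delta c^\dagger_\delta$, along an ultrafilter with $\delta\to0$. Then $a+a^\dagger\ge0$.

By (\ref{pert}) the Laplacians are uniformly bounded below. So $e^{-c_\delta}N_\delta$ has a limit $N$, which is nonzero by (\ref{sup}) and (S2). The normalized functions satisfy
$$
\Delta v_\s\ge\delta(v_\s-v^0_\s)+\delta c_\delta-n\mu .
$$
Unless $v_\s\to-\infty$, the first term on the right tends to zero in $L^1_{loc}$. Hence $N$ is a $(\mu-a/n)$-subsolution. It is nondegenerate on a nonzero torsion free quotient $Q$ of $E$. Stability and corollary \ref{slope} give
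$$
\mu\le\mu(Q)\le\mu-a/n .
$$
So $a\le0$. The same argument for the stable sheaf $E^*$ gives $a^\dagger\le0$. Therefore $a=0$ and $\mu(Q)=\mu$, so $Q=E$. By proposition \ref{det}, $N$ is an HYM norm.
\end{proof}

\begin{prop}\label{ext}
Let $0\to F\to E\stackrel\pi\to Q\to0$ be an exact sequence of torsion free sheaves of slope $\mu$. If $F$ and $Q$ carry HYM norms, so does $E$.
\end{prop}
\begin{proof}
For a rational retraction $\varrho$ of $E$ onto $F$ and $\eta>0$, put
$$
N(\s)=\max\big(N^Q(\pi\s),\ \eta N^F(\varrho\s)\big).
$$
Two retractions differ by a rational map $Q\to F$, whose norm is bounded on $B$. So any finitely many retractions give the same norm $N$ once $\eta$ is small. Over an open subset of $V$ on which one of them is analytic, $v_\s+\frac\mu2|x|^2$ is subharmonic, by the density noted in section 3. We shall find finitely many retractions for which these open sets cover $B$ up to codimension two.

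Fix $x_0\in V$. Each class in $M/k\Lam$ supports a theta function, which is a section of $L^k$. Up to a common constant, its term with exponent $m$ has canonical norm $\exp(-|m-k\nabla q(x)|^2/2k)$. Take $k$ large, $m_0\in M$ nearest to $k\nabla q(x_0)$, and a basis $m_1,\dots,m_n$ of $M$. We get theta functions $\vartheta_0,\vartheta_1,\dots,\vartheta_n$ in which the terms $z^{m_0},z^{m_0+m_1},\dots,z^{m_0+m_n}$ strictly dominate over a polytopal neighbourhood $U$ of $x_0$.

The affine open set $A^\circ=\{\vartheta_0\cdots\vartheta_n\ne0\}$ contains all points over $U$. The ratios $\vartheta_i/\vartheta_0$ define a morphism $\Theta:A^\circ\to T$, which over $U$ is compatible with the maps to $V$.

The locus $Y\subset A^\circ$ where $Q$ is not locally free has dimension at most $n-2$. Apply the tropical basis theorem and the Bieri-Groves theorem \cite{MS} to the closure of $\Theta(Y)$. We get finitely many nonzero Laurent polynomials $\phi_j$ vanishing on $\Theta(Y)$, whose tropical hypersurfaces meet in a polyhedral set of dimension at most $n-2$.

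The extension class over $A^\circ$ is supported on $Y$, so a power $f_j$ of $\phi_j\circ\Theta$ kills it. This gives retractions $\varrho_j$ with $f_j\varrho_j$ regular on $A^\circ$. Over the complement in $U$ of the tropical hypersurface of $\phi_j$, the function $f_j$ is a unit and $\varrho_j$ is analytic.

Cover $B$ by the interiors of finitely many such $U$, and choose $\eta$ small. For $\s\neq0$, the locally bounded function $v_\s+\frac\mu2|x|^2$ is subharmonic outside a closed polar set. So it has a subharmonic extension. The extension equals the function itself by (S1), since $v_\s+\log|f_1|$ is quasi-subharmonic in $U$ and $\log|f_1|$ is continuous.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of theorem \ref{A}]
Semistability, determinants and relative spectra are compatible with field extension. So by lemma \ref{base} we may assume that $K$ is large. An HYM norm restricts to a nondegenerate $\mu(E)$-subsolution on each nonzero subsheaf, so $E$ is semistable by corollary \ref{slope}. The converse follows from a Jordan-H\"older filtration and propositions \ref{stable} and \ref{ext}. The next two assertions are proposition \ref{det} and corollary \ref{uniq}.

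By (\ref{good}), every point $y$ is within $\rho=Ck^{-2/n}$ of $G_k$. By (\ref{two}), $v_\s$ is within $Ck\rho^2=Ck^{1-4/n}$ of a continuous function on $B_\rho(y)$. For $n\le3$ this error tends to zero, so $v_\s$ is continuous at $y$.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
Define $\Xi_E$ over a large extension of $K$. Under a further extension, peak frames stay orthonormal and keep their slopes. Any two extensions lie in a common one, so the choice does not matter. The assertion about $\nabla v_\s$ follows from (S3), and (\ref{slag}) is proposition \ref{lag}.

Let $n=2$ and $\mu=0$, and identify $V$ with $\C$. Then (\ref{slag}) is the Cauchy-Riemann equation for the sheets $\overline{\xi_a}$. So $\overline{\Xi_E}$ is a weakly holomorphic $W^{1,2}$ map from a Riemann surface to the compact K\"ahler manifold $\Sym^r(\C/\overline M)$. Such a map is weakly harmonic, hence smooth \cite{He}, hence holomorphic.
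\end{proof}

We turn to theorem \ref{C}. A destabilizing subsheaf over a finite extension of $K_0$ would spread out to the $E_t$, so $E$ is geometrically stable. It suffices to prove the convergence along an arbitrary nonprincipal ultrafilter on an arbitrary sequence $t\to0$. All limits in $t$ are taken along this ultrafilter.

Let $K'$ be the ring of complex sequences $(c_t)$ with $\lim|c_t|^\ep<\infty$, modulo those for which the limit is zero. With the absolute value $\lim|c_t|^\ep$ this is the complex Robinson field. It is large (see \cite{FG}) and extends $K$.

The flat metric in $c_1(L_t)$ is a constant times $\ep(|ds|^2+|d\theta|^2)$, where $s=x/\ep$. The inner product of $V$ used here depends on $t$ and converges to ours. We compute on $A_t$ in orthonormal coordinates for it. These changes of coordinates tend to the identity, and we suppress them.

Let $\mathcal H_x=L^2(T_{t,x},E_t)$, for the HYM metric and the Haar probability measure. The operators $P_j=-i\nabla^t_{\theta_j}$ are symmetric on $\mathcal H_x$. The holomorphicity of a section $\s$ and the HYM equation give
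$$
\nabla^t_{s_j}\s=P_j\s,\qquad\sum_j[\nabla^t_{s_j},P_j]=-n\mu\ep .
$$
Regard linearly independent holomorphic sections $\s_1,\dots,\s_l$ over $T(\C)$ as a map $\s:\C^l\to\mathcal H_x$. It is injective, since $T_{t,x}$ is totally real of dimension $n$. Let $\Pi$ be the orthogonal projection onto its image. For $y,\xi\in V$ put
$$
\bG=e^\psi\s^*\s,\qquad\psi=\ep^{-1}\big(\mu|x-y|^2-2\xi\cdot(x-y)\big).
$$
Differentiating in $x$, we get
\begin{align}
\ep\,\del_j\bG&=2e^\psi\s^*\big(P_j-\xi_j+\mu(x-y)_j\big)\s,\label{G1}\\
\Delta\bG-\sum_j\del_j\bG\,\bG^{-1}\del_j\bG
&=4\ep^{-2}e^\psi\sum_j(P_j\s)^*(1-\Pi)(P_j\s)\ \ge0 .\label{G2}
\end{align}
In particular, with Hilbert-Schmidt norms,
\begin{equation}\label{G3}
\Delta\Big(\frac\ep2\log\det\bG\Big)=\frac2\ep\sum_j\|(1-\Pi)P_j\Pi\|^2 .
\end{equation}
For $l=1$, this shows that $v^t_\s(x)=\ep\log\|\s\|_{\mathcal H_x}$ satisfies $\Delta v^t_\s\ge-n\mu$.

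Take the generators $s_i$ over $K_0$. Let $q^t\to q$ be the polynomials of the flat metrics on $L_t$, scaled by $\ep$. Multiply the HYM metric by a constant so that the periodic functions $v^t_{s_i}-k_1q^t$ have overall maximum zero. A combination $\s=\sum\phi_is_i$, with Laurent polynomials $\phi_i$ over $K'$, lifts to holomorphic sections $\s^t$ by lifting its coefficients.

\begin{prop}\label{limit}
There is an HYM norm on $E_{K'}$ such that $v^t_{\s^t}\to v_\s$, in the sense of (S2), for all such $\s$ and all lifts.
\end{prop}
\begin{proof}
The functions $v^t_{\s^t}$ are locally bounded above, so they have a limit $v$. Over $K_0$ there are theta functions $\vartheta\ne0$ and $\vartheta_{ia}$ with $\vartheta s_i=\sum_{a\le r}\vartheta_{ia}s_a$. Thus $\vartheta\s=\sum_{a\le r}f_as_a$ with $f_a=\sum_i\phi_i\vartheta_{ia}$, and the same identity holds for each $t$.

The coefficients $a_m^t$ of these series satisfy $\ep\log|a^t_m|\le C-c|m|^2$. Hence the limit of $\ep\log\sup_{T_{t,x}}|f^t_a|$ is at most $\log|f_a|_x$. For almost every $x$ one term of $\vartheta$ dominates, and then $\ep\log|\vartheta^t|\to\log|\vartheta|_x$ uniformly on $T_{t,x}$. So almost everywhere
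$$
v\le\max_a\log|f_a|-\log|\vartheta|+k_1q\le v^0_\s+C .
$$
Applied to the difference of two lifts, this shows that $v=v_\s$ depends only on $\s$.

The other relations (\ref{ax}), for Laurent polynomials $f$, pass to the limit in the same way. So does $\Lam$-equivariance, since $\Lam$ multiplies the $s_i$ by monomials. By density we obtain a $\mu$-subsolution, which is nonzero by our normalization. It is nondegenerate by stability and corollary \ref{slope}. By proposition \ref{det} it is an HYM norm.
\end{proof}

By theorem \ref{B} the multisection of this norm is $\Xi_E$, whatever the ultrafilter. It remains to compare its multiplicities with the holonomy.

\begin{lem}\label{eigen}
Let $y\in G_k$, and let $\xi$ be a slope at $y$ of multiplicity $l$. For small $\rho$, there are subsets of $B_\rho(y)$ of limiting relative measure at least $1-C_k\rho$, over which $\mathcal H_x$ has an $l$-dimensional subspace on which
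$$
\sum_j\|(P_j-\xi_j)e\|^2\le\rho\,\|e\|^2 .
$$
\end{lem}
\begin{proof}
Take the $l$ sections of slope $\xi$ in a peak frame at $y$. By density we may assume that they are polynomial combinations of the $s_i$. Form $\bG$ from their lifts. For unit vectors $c_t\in\C^l$, the corresponding vector over $K'$ has largest entry of absolute value one. So proposition \ref{limit} and (\ref{two}) show that
\begin{equation}\label{pinch}
\frac\ep2\log(c_t^*\bG c_t)\ \text{ converges on } B_{3\rho}(y)\text{ to a function bounded by }C_k\rho^2
\end{equation}
in absolute value. In particular the lifts are linearly independent.

Put $\gamma=C'\rho^2$, with $C'$ large compared with this $C_k$, and put $\bH=I+e^{2\gamma/\ep}\bG$. By Hartogs' lemma, $I\le\bH\le e^{4\gamma/\ep}I$ on $B_{2\rho}(y)$.

View $\bH$ as a map to the space of positive hermitian matrices, with the metric $\tr(\bH^{-1}d\bH)^2$ of nonpositive curvature. Its tension field is $\Delta\bH-\sum\del_j\bH\,\bH^{-1}\del_j\bH$. This is a nonnegative matrix, by (\ref{G2}) and $\bH\ge e^{2\gamma/\ep}\bG$. The function $\frac12\tr(\log\bH)^2$ is half the squared distance from $I$, so its Hessian on the target is at least the metric. Since also $\log\bH\ge0$, we have $\Delta\frac12\tr(\log\bH)^2\ge|d\bH|^2$. Integration against a cut-off function gives
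\begin{equation}\label{en}
\int_{B_{3\rho/2}(y)}\ep^2|d\bH|^2\le C\gamma^2\rho^{n-2}\le C_k\rho^{n+2}.
\end{equation}

Let $Y_t\subset B_\rho(y)$ be the set where $\bG$ has an eigenvalue at most $e^{-\gamma/\ep}$. We claim that $|Y_t|\to0$. Suppose not, and cut $V$ into cubes of a small side independent of $t$. By (\ref{en}) and the Poincar\'e inequality on the cubes, the side can be chosen so that some $x_t\in Y_t$ satisfies
$$
\ep\operatorname{dist}(\bH(x),\bH(x_t))\le\gamma/4
$$
for $x$ in half of its cube. Let $c_t$ be a unit eigenvector for the least eigenvalue of $\bG(x_t)$. On that half, $\frac\ep2\log(c_t^*\bG c_t)\le-\frac38\gamma+o(1)$. This contradicts (\ref{pinch}).

On $B_\rho(y)\setminus Y_t$ we have $\bG\le e^{-2\gamma/\ep}\bH\le2\bG$. So (\ref{G1}) and (\ref{en}) give
$$
\int_{B_\rho(y)\setminus Y_t}\sum_j\|\Pi(P_j-\xi_j)\Pi\|^2\le C_k\rho^{n+2}.
$$
The subharmonic functions $\frac\ep2\log\det\bG$ are bounded above on $B_{2\rho}(y)$, and bounded below on $B_\rho(y)\setminus Y_t$. So their Laplacians have bounded mass on $B_\rho(y)$. By (\ref{G3}), the integral of $\sum_j\|(1-\Pi)P_j\Pi\|^2$ over $B_\rho(y)$ tends to zero. Chebyshev's inequality now proves the lemma, with the image of $\Pi$ as the subspace.
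\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
By the Chern-Weil formula, the mean square of the curvature of $\nabla^t$ is $O(\ep^2)$ in the metric $|ds|^2+|d\theta|^2$. So, outside a set of $x$ of measure $O(\ep)$ in any fixed ball, the energy on the unit neighbourhood of $T_{t,x}$ is at most $\ep$. Apply the small energy regularity and compactness theorems for Yang-Mills connections \cite{Na}. For these $x$, the restriction of $\nabla^t$ is uniformly $o(1)$-close, with any fixed number of derivatives, to some flat connection $\bigoplus_a(d+i\,\xi^t_a(x)\cdot d\theta)$.

For this flat connection the operator $\sum_j(P_j-\xi_j)^2$ has the eigenvalues $|\xi^t_a+m-\xi|^2$, $m\in M$. Let $y$ and $\xi$ be as in lemma \ref{eigen}. Where its conclusion holds, the min-max principle shows that at least $\nu(y,\xi)$ of the $\xi^t_a(x)$ are within $2\sqrt\rho$ of $\xi$ in $V/M$. The multiplicities at $y$ add up to $r$. So, for small $\rho$, the tuple $\{\xi^t_a(x)\}$ is within $C\sqrt\rho$ of $\Xi_E(y)$, outside a subset of $B_\rho(y)$ of limiting relative measure at most $C_k\rho$.

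Let $\beta\in L^\infty$ be the weak-$*$ limit of the indicator functions of the exceptional sets in the theorem. Almost every $y$ lies in some $G_k$, is a point of approximate continuity of $\Xi_E$, and is a Lebesgue point of $\beta$. Letting $\rho\to0$ gives $\beta(y)=0$ at these points. Hence the measure of the exceptional set tends to zero.
\end{proof}

\begin{proof}[Proof of corollary \ref{D}]
Off $Z$ we have $v_\s=\max_a(\log|g_a|+f_a)$, so $v_\s+\frac\mu2|x|^2$ is subharmonic there. It is continuous and $Z$ is polar, so $N$ is an HYM norm. Its slopes are the $\nabla f_a$.

Over a large field, let $F$ be a nonzero subsheaf of slope $\mu$. The restriction of $N$ to $F$ is HYM, and its multiplicities are at most those of $E$. Since $\Xi_F$ is of class $W^{1,2}$, its graph over $B\setminus Z$ is a union of components of the covering. If the covering is connected, $F$ has rank $r$, so $E$ is stable. The last assertion follows from the openness of stability and theorem \ref{C}.
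\end{proof}

\section{Miscellaneous}

\noindent
1. Sharpness.\\

Every constant norm on $K^r$ gives an HYM norm on the trivial bundle. So in theorem \ref{A} one cannot ask for uniqueness up to a scalar. The integral inequality in (\ref{slag}) is an equality for line bundles. It is strict for the ideal sheaf of a point on a surface, where $\Xi_E$ is the zero section. The missing part corresponds to a fiber of the mirror, which a multisection does not record.\\

\noindent
2. Regularity and flat bundles.\\

For $n\ge3$ we have proved that $\Xi_E$ is of class $W^{1,2}$, and $Ck$-Lipschitz outside a set of measure $C/k^2$. We have not proved that it is smooth outside a set of codimension two, nor that HYM norms are continuous for $n\ge4$. We have also not attached a flat bundle to the Lagrangian. The spaces $\widetilde E_{x,\xi}$ are natural candidates for its fibers.\\

\noindent
3. Other varieties.\\

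Lemmas \ref{orth} and \ref{eigen} are local, and so is the comparison argument in lemma \ref{perron}. The essential use of the abelian variety is the average over the twists $L_{k,\alpha}$ in proposition \ref{count}. An extension to general maximally degenerate Calabi-Yau manifolds would need a substitute for this average, and control near the singularities of the affine structure.

\end{document}
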